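\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corollary}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}
\newtheorem{example}[theo]{Example}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Comm}{\mathcal{C}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\ind}[1]{\mathbf{1}_{#1}}

\title{Poisson rigidity for horocycle flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider ergodic point processes which are invariant under the horocycle flow of an infinite nilpotent cover of a compact hyperbolic surface, and whose intensity is a multiple of the Haar measure. We prove that such a process is Poisson as soon as its pair correlation measure is absolutely continuous. When the compact surface is arithmetic, we describe all these processes: each is the independent union of a Poisson process of algebraic clusters and of at most countably many single algebraic clusters. No moment beyond the first is assumed.
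\end{abstract}

\maketitle

\section{Introduction}

When infinitely many particles move without interaction under a measure preserving dynamics, the Poisson process is always an invariant state. One would like to know when it is essentially the only one. The Gaussian model for this question is the theorem of Foia\c{s} and Str\u{a}til\u{a}~\cite{FS}, by which certain covariances force an ergodic stationary process to be Gaussian.

A Poisson counterpart was found by Janvresse, Roy and de la Rue~\cite{sushis,splittings}. They show that ergodic invariant point processes are Poisson cluster processes, under two hypotheses. First, all invariant Radon measures with absolutely continuous marginals, on all Cartesian powers of the transformation, must be the obvious ones. This is their property~(P), and a transformation satisfying it was built for the purpose by cutting and stacking~\cite{nfc}. Second, the process must have moments of all orders. Whether two moments are enough is asked at the end of \cite[Section~4]{splittings}.

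In view of Ratner's joining theorem~\cite{Ratner83}, horocycle flows are the natural place to look for this rigidity in a classical system. On regular covers of compact surfaces, their invariant Radon measures were classified by Sarig and Ledrappier~\cite{Sarig,LS}. Twofold joinings with locally finite marginals were classified by Mohammadi and Oh for geometrically finite surfaces~\cite{MO}, and by Pan for $\ZZ$- and $\ZZ^2$-covers~\cite{Pan}. These joining theorems do not apply to the moment measures of a point process, which have any number of coordinates, have infinite marginals, and need not be locally finite.

Here we establish Poisson rigidity for the horocycle flow of any infinite nilpotent cover of a compact hyperbolic surface, for instance a $\ZZ^d$-cover, and we assume only a first moment. Let $N$ be an ergodic invariant point process whose intensity is a multiple of the Haar measure. \emph{If its pair correlation measure is absolutely continuous, then $N$ is Poisson} (Corollary~\ref{cor:FS}). In particular, as in the Foia\c{s}--Str\u{a}til\u{a} theorem, the covariance of the Poisson process determines its law. When the compact surface is arithmetic, no assumption on pairs is needed: \emph{$N$ is always the independent union of a Poisson process of clusters and of at most countably many single clusters, where the points of a cluster are related by the commensurator and the flow} (Theorems~\ref{thm:structure} and~\ref{thm:arithmetic}).

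The main tool is a large sieve (Theorem~\ref{thm:sieve}): a given bounded function of time correlates with very few long horocycle arcs. It singles out a very thin set of \emph{linked} pairs, off which we obtain polynomially small errors. On the other hand, only a power of $\log T$ particles can visit a bounded set before time $T$. Comparing the two, we show that pairwise unlinked particles are exactly independent (Theorem~\ref{thm:independence}).

Several ingredients are borrowed. Shearing of nearby orbits goes back to Marcus~\cite{Marcus} and Ratner~\cite{Ratner83}, and the sieve is a quantitative relative of her finite fibre argument. The Casimir operator was used to control horocycle averages in~\cite{Ratner87,Burger}, and autocorrelations along an orbit are exploited in a similar way by Venkatesh~\cite{Venkatesh}. The recursion on moments in Section~\ref{sec:structure} follows \cite[Theorem~2.1]{splittings}. Section~\ref{sec:arithmetic} is a closing lemma of the kind used for effective equidistribution in finite volume~\cite{EMV,LMW}.

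\subsection{Nilpotent covers}

In $G=\mathrm{PSL}_2(\RR)$ we set
\[
u_t=\begin{pmatrix}1&t\\0&1\end{pmatrix},\quad
v_t=\begin{pmatrix}1&0\\t&1\end{pmatrix},\quad
a_s=\begin{pmatrix}e^{s/2}&0\\0&e^{-s/2}\end{pmatrix},\quad U=\{u_t:t\in\RR\}.
\]

\begin{definition}
A \emph{nilpotent cover} is a space $X=\Gamma\backslash G$, where $\Gamma$ is a normal subgroup of a torsion-free cocompact lattice $\Gamma_0$, and $\Gamma_0/\Gamma$ is infinite and nilpotent.
\end{definition}

The horocycle flow $x\mapsto xu_t$ preserves the infinite Haar measure $m$ on $X$. A left-invariant Riemannian metric on $G$ induces a distance $d$ on $X$, with injectivity radius bounded below. We write $|x|$ for the distance from $x$ to a base point. We use three known facts.
\begin{itemize}
\item For some integer $D\ge1$, balls of radius $r\ge1$ have measure $\asymp r^D$ \cite{Bass}.
\item For $t\ge1$, the heat kernel of the surface $\Gamma\backslash\mathbb H^2$ between points at distance $r$ is at most $Ct^{-D/2}e^{-r^2/Ct}$ \cite{SC}.
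\item The horocycle flow is ergodic for $m$ \cite{Kaimanovich,LS}.
\end{itemize}

On a product of nilpotent covers the flow acts diagonally, and we set
\[
A_TF(z):=\frac1T\int_0^TF(zu_t)\,dt.
\]
We write $F\circ u_t$ for $z\mapsto F(zu_t)$, and $\partial_u,\partial_v,\partial_a$ for the derivatives along the three subgroups. The map $z\mapsto zu_t$ is $O(1+t^2)$-Lipschitz and moves points by $O(\log(2+|t|))$. The letter $C$ and the signs $\lesssim$, $O(\cdot)$ refer to constants that depend only on the data fixed in the statement at hand. A \emph{dyadic} $T$ is a power of $2$.

\subsection{$U$-point processes}

Throughout, $(\Omega,\mathcal F,\PP,(S_t)_{t\in\RR})$ is an \emph{ergodic} probability preserving flow. The next definition is the version for flows of the integrable $T$-point processes of~\cite{sushis}.

\begin{definition}
A \emph{$U$-point process} on $X$ is a random locally finite subset $N\subset X$, defined on $\Omega$, such that $N\circ S_t=Nu_t$ and whose intensity $E\mapsto\EE[N(E)]$ is locally finite and absolutely continuous with respect to $m$.
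\end{definition}

Here $N(E)=\#(N\cap E)$. By ergodicity of $m$, the intensity is a multiple of $m$. The \emph{pair correlation measure} of $N$ gives to a subset of $X^2$ the expected number of pairs of distinct points of $N$ in it. It may be infinite on bounded sets.

\subsection{Clusters}

The commensurator $\Comm$ of $\Gamma_0$ is the countable group of those $g\in G$ for which $\Gamma_0\cap g^{-1}\Gamma_0g$ has finite index in $\Gamma_0$.

\begin{definition}
Two points $\Gamma x$ and $\Gamma y$ are \emph{commensurable} if $y\in\Comm xU$. The \emph{clusters} of $N$ are the classes of this equivalence relation restricted to $N$.
\end{definition}

A commensurability class is a countable union of horocycles. When $\Comm=\Gamma_0$, it is an orbit of the group generated by the flow and the deck transformations.

\begin{example}
Let $\Pi$ be a Poisson process of intensity $m$, and $\gamma$ a deck transformation. Then $\Pi\cup\gamma\Pi u_1$ is a $U$-point process whose clusters form a Poisson process, like the SuShis of~\cite{sushis}. A different example is the whole fibre of $X$ above a uniform random point of $\Gamma_0\backslash G$. This $U$-point process consists of a single cluster.
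\end{example}

\section{Long horocycle arcs}

For a function $f$ on $X$, $w\in X$ and $T\ge1$, set
\[
f^T_w(\tau):=f(wu_\tau a_{-\log T}).
\]
If $w=xa_{\log T}$, then $f_w^T(\tau)=f(xu_{T\tau})$. Scalar products of such functions are taken in $L^2[0,1]$.

Let $g\in G$ be at a small distance $\delta$ from the identity $e$, and let $g\cdot\tau$ denote its M\"obius action. For $|\tau|\le2$, the matrix $u_{-g\cdot\tau}gu_\tau$ is lower triangular and $O(\delta)$-close to $e$. Hence
\begin{equation}\label{eq:shear}
d\bigl(wgu_\tau a_{-\log T},\,wu_{g\cdot\tau}a_{-\log T}\bigr)\lesssim\delta .
\end{equation}
The derivative of $\tau\mapsto g\cdot\tau$ is $1+O(\delta)$. Moreover $g\cdot\tau-\tau$ is, up to a factor $1+O(\delta)$, a polynomial of degree at most $2$ whose largest coefficient has size $\asymp\delta$. It follows that
\begin{equation}\label{eq:lip}
\Bigl|\int_0^1f^T_{wg}-\int_0^1f^T_w\Bigr|\lesssim\delta\|f\|_{C^1},
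\qquad
\sup_{[0,1]}|f^T_{wg}-f^T_w|\lesssim T\delta\|f\|_{C^1}.
\end{equation}
The first estimate also holds on a product, with the same $g$ acting on each coordinate.

Suppose now that $\delta\le h/T$, with $1\le h\le T^{1/4}$ and $T$ large. Put $L=T^{1/2}$ and $p_g(t)=T\,g\cdot(t/T)-t$. Then $|p_g|\lesssim h$ and $|p_g'|\lesssim h/T$ on $[0,2T]$. So for $w=xa_{\log T}$, $t\in[0,T]$ and $t'\in[0,L]$,
\begin{equation}\label{eq:lag}
f^T_{wg}\bigl((t+t')/T\bigr)=(f\circ u_{p_g(t)})(xu_{t+t'})+O\bigl(\|f\|_{C^1}h/L\bigr).
\end{equation}
If $\delta=h/T$, the proportion of $t\in[0,T]$ with $|p_g(t)|\le y$ is $O(\sqrt{y/h})$, whence
\begin{equation}\label{eq:sublevel}
\frac1T\int_0^T\frac{dt}{1+|p_g(t)|}\lesssim h^{-1/2}.
\end{equation}

We will often cut an arc into $q$ pieces of length $T'=T/q$. For $0\le i<q$, set $w^{(i)}=wu_{i/q}a_{-\log q}$. Then
\begin{equation}\label{eq:cut}
f^T_w\bigl((i+\tau)/q\bigr)=f^{T'}_{w^{(i)}}(\tau),
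\end{equation}
and the inverse of the map $w\mapsto w^{(i)}$ is $O(q)$-Lipschitz.

\begin{lemma}\label{lem:heat}
\textup{(i)} For every nonnegative $f\in C_c(X)$,
\[
c(f):=\sup_{T\ge2}\ (\log T)^{D/2}\sup_XA_Tf<\infty .
\]
\textup{(ii)} For each $\delta>0$ there is $C_\delta$ such that, for every finite measure $\nu\ll m$,
\[
\limsup_{s\to\infty}\nu\{x:|xa_s|>C_\delta\sqrt s\}\le\delta\,\nu(X).
\]
\end{lemma}

\begin{proof}
(i) Let $s=\log T$. We thicken the arc by averaging over $g$ in a fixed small ball and using~\eqref{eq:shear}. This gives
\[
A_Tf(x)\lesssim\int\varphi_1(w)\varphi_2(wa_{-s})\,dm(w),
\]
where $\varphi_1,\varphi_2$ are the indicators of two discs of bounded radius in the surface. The right-hand side is a constant times $\langle\varphi_1,\Phi_s(\mathcal L)\varphi_2\rangle$, where $\mathcal L\ge0$ is the Laplacian and
\[
\Phi_s\bigl(\sigma(1-\sigma)\bigr)=\frac1{2\pi}\int_0^{2\pi}(\cosh s+\sinh s\cos\theta)^{-\sigma}d\theta .
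\]
This is $O(e^{-\sigma s})$ for $0\le\sigma\le1/4$, and $O(e^{-s/5})$ for $1/4\le\operatorname{Re}\sigma\le1/2$. Thus $|\Phi_s(\lambda)|\lesssim e^{-\lambda s}+e^{-s/5}$ for all $\lambda\ge0$. The heat kernel bound gives $\langle|\Phi_s|(\mathcal L)\varphi_i,\varphi_i\rangle\lesssim s^{-D/2}$, and we conclude by the Cauchy--Schwarz inequality.

(ii) At time $s$, the Brownian motion generated by $-\mathcal L$ on $\mathbb H^2$ lies in a uniform direction from its origin, at a distance $r_s$ such that $(r_s-s)/\sqrt s$ is tight. By the heat kernel and volume bounds, its displacement in $\Gamma\backslash\mathbb H^2$, divided by $\sqrt s$, is also tight. So $|xa_s|/\sqrt s$ is tight when $x$ is uniform above a fixed disc.

Consider the functions $\varphi_s(x)=\min\{1,(|xa_s|/\sqrt s-C_\delta+1)_+\}$. Since $d(xu_ta_s,xa_s)\lesssim|t|e^{-s}$, their weak-$*$ limit points in $L^\infty(m)$ are $U$-invariant, hence constant. By tightness, these constants are at most $\delta$ if $C_\delta$ is large.
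\end{proof}

\section{A large sieve for horocycle arcs}

A \emph{test function} is a smooth real function $\chi$, supported in a ball of radius $1$, whose derivatives of order at most $30$ in $\partial_u,\partial_v,\partial_a$ are bounded by $1$. We always write $\psi:=\partial_u^7\chi$. All estimates below are uniform in $\chi$.

\subsection{Almost orthogonality}

\begin{lemma}\label{lem:auto}
For $L\ge1$ and $|h|\le L^{1/40}$,
\[
\sup_X|A_L(\psi\cdot\psi\circ u_h)|\lesssim\frac1{1+|h|}.
\]
\end{lemma}

\begin{proof}
We may assume $|h|\ge1$. Let $\square=\partial_a^2-\partial_a+\partial_u\partial_v$ be the Casimir operator on $L^2(m)$, and $P$ its spectral projection for $[-1,1]$, which commutes with $G$. The trivial representation and the complementary series have Casimir values in $(-1/4,0]$, so the range of $1-P$ is tempered. By~\cite{CHH}, smooth vectors $F$ in this range satisfy
\[
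|\langle F\circ u_t,F\rangle|\lesssim(1+|t|)^{-2/3}\|F\|_{W^2}^2,
\]
where $W^r$ is the $L^2$ Sobolev space of order $r$. For such vectors $\|A_LF\|_2\lesssim L^{-1/3}\|F\|_{W^2}$. For any $F\in C_c^\infty(X)$ we also have $\|A_LP\square F\|_2\le\|A_LF\|_2$ and $\|A_L\partial_u\partial_vF\|_2\le2\|\partial_vF\|_2/L$. Therefore
\begin{equation}\label{eq:casimir}
\|A_L(\partial_a^2-\partial_a)F\|_2\le\|A_LF\|_2+CL^{-1/3}\|F\|_{W^4}.
\end{equation}

Say that a function has \emph{type $j$} if it is of the form $f\cdot(\partial_u^j\chi')\circ u_h$, where $f$ and $\chi'$ are obtained from $\chi$ by applying polynomials in $\partial_u,\partial_v,\partial_a$ that do not depend on $h$. We claim that such a function $F$ satisfies
\[
\|A_LF\|_2\lesssim|h|^{1-j}+h^6L^{-1/3}.
\]
This is trivial for $j\le1$. For $j\ge2$, set $F_0=f\cdot(\partial_u^{j-2}\chi')\circ u_h$, so that $\|F_0\|_{W^4}\lesssim h^8$. The identities $\partial_a(\varphi\circ u_h)=(\partial_a\varphi+h\partial_u\varphi)\circ u_h$ and $\partial_a\partial_u^n=\partial_u^n(\partial_a+n)$ give
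\[
(\partial_a^2-\partial_a)F_0=h^2F+hF_1+F_2,
\]
where $F_1$ and $F_2$ are finite sums of functions of type $j-1$ and $j-2$ respectively. The claim follows by induction from~\eqref{eq:casimir} applied to $F_0$.

We use the claim for $F=\psi\cdot\psi\circ u_h$, which has type $7$. The induction then involves fewer than $30$ derivatives of $\chi$. Suppose $|A_LF(x)|=\eta$. As $\|F\|_{C^1}\lesssim h^2$, the first estimate in~\eqref{eq:lip} shows that $|A_LF|\ge\eta/2$ on a set of measure $\gtrsim(\eta/h^2)^3$. Hence
\[
\eta^5\lesssim h^6\|A_LF\|_2^2\lesssim h^{-6}+h^{18}L^{-2/3}\lesssim h^{-6}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:orth}
If $d(w,w')=h/T$ with $0<h\le T^{1/100}$, then $|\langle\psi^T_w,\psi^T_{w'}\rangle|\lesssim h^{-1/2}$.
\end{lemma}

\begin{proof}
We may assume that $h\ge1$ and that $T$ is large. Write $w=xa_{\log T}$ and $w'=wg$ with $d(g,e)=h/T$. By~\eqref{eq:lag}, with $L=T^{1/2}$,
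\[
\langle\psi^T_w,\psi^T_{w'}\rangle=\frac1T\int_0^TA_L(\psi\cdot\psi\circ u_{p_g(t)})(xu_t)\,dt+O(h/L).
\]
It remains to apply Lemma~\ref{lem:auto} and~\eqref{eq:sublevel}.
\end{proof}

\begin{lemma}\label{lem:bessel}
Let $W\subset X$ have diameter at most $1$. Let $b$ and $e_w$ $(w\in W)$ be real functions on $[0,1]$, bounded by $1$, such that for all $w\ne w'$ in $W$,
\[
|\langle e_w,b\rangle|\ge\eta,\qquad|\langle e_w,e_{w'}\rangle|\lesssim\bigl(Td(w,w')\bigr)^{-1/2},
\]
where $0<\eta\le1$. Then $W$ is covered by $O(\eta^{-14})$ balls of radius $1/T$.
\end{lemma}

\begin{proof}
Take $J$ points of $W$ at mutual distances at least $C\eta^{-4}/T$. For $C$ large, the scalar products of the corresponding $e_w$ are at most $\eta^2/2$ in absolute value. With suitable signs we get $J^2\eta^2\le\|\sum\pm e_w\|^2\le J+J^2\eta^2/2$, so $J\le2\eta^{-2}$. Finally, $X$ has dimension $3$, so the part of $W$ in a ball of radius $C\eta^{-4}/T$ is covered by $O(\eta^{-12})$ balls of radius $1/T$.
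\end{proof}

\subsection{The sieve}

For a test function $\chi$ and a measurable $b:[0,1]\to[-1,1]$, set
\[
Z_T(b,\eta):=\{w\in X:|\langle\psi^T_w,b\rangle|\ge\eta\}.
\]

\begin{theo}\label{thm:sieve}
For each $\theta>0$ there is $\varepsilon>0$ such that, for all large $T$ and all $\chi$ and $b$, the set $Z_T(b,T^{-\varepsilon})$ is covered by $T^\theta$ balls of radius $1/T$.
\end{theo}

\begin{proof}
Let $J(T,\eta)$ be the largest cardinality of a $1/T$-separated subset of $Z_T(b,\eta)$, over all $\chi$ and $b$. Since $Z_T(b,\eta)$ lies within distance $O(\log T)$ of the support of $\chi$, polynomial growth gives $J(T,\eta)\lesssim T^4$.

Let $W$ be such a separated set, $q=\lfloor T^{1/300}\rfloor$ and $T'=T/q$. Put $b_i(\tau)=b((i+\tau)/q)$. By~\eqref{eq:cut}, each $w\in W$ satisfies $w^{(i)}\in Z_{T'}(b_i,\eta/2)$ for at least $\eta q/2$ indices $i$. So a single index $i$ works for a proportion at least $\eta/2$ of $W$. The set $Z_{T'}(b_i,\eta/2)$ is covered by $J(T',\eta/2)$ balls of radius $1/T'$. The preimage of each ball under $w\mapsto w^{(i)}$ has diameter $O(q^2/T)$, so it contains $O(\eta^{-14})$ points of $W$ by Lemmas~\ref{lem:orth} and~\ref{lem:bessel}. Thus, for large $T$,
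\[
J(T,\eta)\lesssim\eta^{-15}J(T',\eta/2),\qquad T'\le T^{1-1/400}.
\]
Iterating a fixed number $n$ of times, we get $J(T,\eta)\le C_n\eta^{-15n}T^{4(1-1/400)^n}$. We choose $n$ large, and then $\varepsilon$ small.
\end{proof}

\subsection{Linked points}

On each nilpotent cover we fix a sequence of test functions $(\chi_j)_{j\ge1}$, with $\chi_j$ supported in $\{|x|\le Cj\}$, having the following property. On a product of $k$ covers, every $F\in C_c^\infty$ has an expansion
\begin{equation}\label{eq:frame}
F=\sum_{\mathbf j}c_{\mathbf j}\,\chi_{j_1}\otimes\cdots\otimes\chi_{j_k},
\qquad\sum_{\mathbf j}j_1\cdots j_k|c_{\mathbf j}|\lesssim\|F\|_*:=\varrho^r\|F\|_{C^r}.
\end{equation}
Here $\varrho\ge1$ is the radius of a ball around the base point containing the support of $F$, and $r$ depends only on the product. To obtain the sequence, take a partition of unity and charts which are periodic under the deck group, and number the charts by their distance to the base point. Multiply the $n$-th real Fourier mode of the $i$-th chart by a cutoff, normalize it, and give it an index between $i$ and $(i+n)^2$. Then~\eqref{eq:frame} follows from polynomial growth and the decay of Fourier coefficients.

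For a point $z$ in a product of $k\ge2$ covers, we measure the dependence of $z_1$ on the other coordinates by
\[
\Delta_T(z):=\sup_{\mathbf j}\frac{|A_T(\psi_{j_1}\otimes\chi_{j_2}\otimes\cdots\otimes\chi_{j_k})(z)|}{j_1\cdots j_k}\le1.
\]
For $T\ge1$ this function is $O(T^2)$-Lipschitz. Let $\partial_u^{(1)}$ and $A_R^{(1)}$ denote the operators $\partial_u$ and $A_R$ acting on the first coordinate only. By~\eqref{eq:frame},
\begin{equation}\label{eq:derivative}
|A_T((\partial_u^{(1)})^7F)(z)|\lesssim\|F\|_*\Delta_T(z).
\end{equation}
We have $1-A_R^{(1)}=\partial_u^{(1)}B_R$, where $B_RF(z)=-\int_0^R(1-t/R)F(z_1u_t,z_2,\dots,z_k)\,dt$. Apply~\eqref{eq:derivative} to $B_R^7F$ and expand $(1-A_R^{(1)})^7$. We obtain, for $R\ge1$,
\begin{equation}\label{eq:average}
|A_TF(z)|\le2^7A_T\bigl(\sup\nolimits_{z_1}|A_R^{(1)}F|\bigr)(z_2,\dots,z_k)+CR^C\|F\|_*\Delta_T(z).
\end{equation}

\begin{definition}
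Two points $x,y$ of nilpotent covers are \emph{linked} if, for every $\varepsilon>0$, we have $\Delta_T(x,y)\ge T^{-\varepsilon}$ for all large dyadic $T$.
\end{definition}

This Borel relation is invariant under the diagonal flow. It is symmetric, because integration by parts gives $\Delta_T(y,x)=\Delta_T(x,y)+O(1/T)$.

The inequality $\Delta_T\ge T^{-\varepsilon}$ involves only indices $j_i\le T^\varepsilon$. So Theorem~\ref{thm:sieve} provides, for each $\theta>0$, an $\varepsilon>0$ such that for all large $T$ and all $y$,
\begin{equation}\label{eq:cover}
\{xa_{\log T}:\Delta_T(x,y)\ge T^{-2\varepsilon}\}\text{ is covered by $T^\theta$ balls of radius $1/T$.}
\end{equation}
We fix $\varepsilon_0\in(0,1/2)$ for which this holds with $\theta=1/2$.

\begin{prop}\label{prop:thin}
For each $y$, the set of points linked to $y$ has Hausdorff dimension at most $1$. In particular, linked pairs form a Haar null set.
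\end{prop}

\begin{proof}
By~\eqref{eq:shear}, the image under $a_{-\log T}$ of a ball of radius $1/T$ lies within $O(1/T)$ of a horocycle arc of bounded length. So the points $x$ occurring in~\eqref{eq:cover} are covered by $O(T^{1+\theta})$ balls of radius $1/T$. A point linked to $y$ occurs there for all large dyadic $T$, and $\theta$ is arbitrary.
\end{proof}

\subsection{From pairs to tuples}

With $L=T^{1/2}$, call a pair $(x,y)$ \emph{$T$-regular} if $A_T\Delta_L(x,y)\le L^{-\varepsilon_0}$. By~\eqref{eq:cover}, for all $y$ and $t$, the set of $x$ with $\Delta_L(xu_t,yu_t)\ge L^{-2\varepsilon_0}$ has measure $O(L^{-5/2})$. Hence the integral of $A_T\Delta_L$ over a bounded set is $O(L^{-2\varepsilon_0})$. By Markov's inequality and the Borel--Cantelli lemma, Haar almost every pair is $T$-regular for all large dyadic $T$.

The point of the next proposition is that the exceptional set does not depend on~$z_2$.

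\begin{prop}\label{prop:tuples}
Consider a product of $k\ge3$ nilpotent covers. There is $\varepsilon>0$ such that the following holds for all large $T$ and all $z_3,\dots,z_k$. For $z_1$ outside a set of measure at most $T^{-\varepsilon}$, and for every $z_2$ such that $(z_1,z_2)$ is $T$-regular, we have $\Delta_T(z)<T^{-\varepsilon}$.
\end{prop}

\begin{proof}
We will choose $\kappa>0$ small, and then $\varepsilon<\kappa$ small. Put $H=T^\kappa$ and $\eta=T^{-\varepsilon}$. Fix indices $j_1,\dots,j_k\le T^\varepsilon$, and write $\psi=\psi_{j_1}$, $\chi=\chi_{j_2}$ and $b(\tau)=\prod_{i\ge3}\chi_{j_i}(z_iu_{T\tau})$. Let $W$ be the set of pairs $(w,\tilde w)=(z_1,z_2)a_{\log T}$ such that $(z_1,z_2)$ is $T$-regular and $|\langle\psi^T_w\chi^T_{\tilde w},b\rangle|\ge\eta$. We have to bound the measure of the first projection of $W$.

Take two elements $(w,\tilde w)$ and $(wg,\tilde w\tilde g)$ of $W$, with $d(g,e)=h/T$, $1\le h\le H$, and $d(\tilde g,e)\le H/T$. By~\eqref{eq:lag},
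\[
\langle\psi^T_w\chi^T_{\tilde w},\psi^T_{wg}\chi^T_{\tilde w\tilde g}\rangle=\frac1T\int_0^TA_LF_t(z_1u_t,z_2u_t)\,dt+O(H/L),
\]
where $F_t=(\psi\cdot\psi\circ u_{p_g(t)})\otimes(\chi\cdot\chi\circ u_{p_{\tilde g}(t)})$ satisfies $\|F_t\|_*\lesssim H^C$. Inequality~\eqref{eq:average} with $R=(CH)^{40}$, together with Lemma~\ref{lem:auto}, gives
\[
|A_LF_t|\lesssim\frac1{1+|p_g(t)|}+H^C\Delta_L .
\]
By~\eqref{eq:sublevel} and regularity, if $\kappa$ is small enough,
\begin{equation}\label{eq:orth2}
|\langle\psi^T_w\chi^T_{\tilde w},\psi^T_{wg}\chi^T_{\tilde w\tilde g}\rangle|\lesssim h^{-1/2}+H^CL^{-\varepsilon_0}\lesssim h^{-1/2}.
\end{equation}

Let $q=\lfloor T^{\kappa/3}\rfloor$ and $T'=T/q$, and define $b_i$ as before. For each element of $W$ there is an $i<q$ with $|\langle\psi^{T'}_{w^{(i)}}\chi^{T'}_{\tilde w^{(i)}},b_i\rangle|\ge\eta$. The point $\tilde w^{(i)}$ then lies within $O(\log T)$ of the support of $\chi$. In that region take a $c\eta/T'$-dense set of $O((T'/\eta)^3(\log T)^C)$ points, with $c$ a small constant, and let $y$ be a point of this set closest to $\tilde w^{(i)}$. By the second estimate in~\eqref{eq:lip},
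\[
w^{(i)}\in Z_{T'}(\chi^{T'}_yb_i,\eta/2).
\]
For $\varepsilon$ small, Theorem~\ref{thm:sieve} covers this set by $q$ balls of radius $1/T'$.

Group the elements of $W$ according to $i$, $y$ and the ball. There are $O(q^2(T'/\eta)^3(\log T)^C)$ groups, each of diameter $O(q^2/T)\le H/T$. By~\eqref{eq:orth2} and Lemma~\ref{lem:bessel}, the first projection of each group has measure $O(\eta^{-14}T^{-3})$. Summing over the groups and over the indices $j_1,\dots,j_k$, we find a total measure
\[
O\bigl(T^{k\varepsilon}\eta^{-17}q^{-1}(\log T)^C\bigr),
\]
which is at most $T^{-\varepsilon}$ if $\varepsilon$ is small.
\end{proof}

\section{Independence of unlinked points}

Let $N_1,\dots,N_k$ be $U$-point processes on nilpotent covers $X_1,\dots,X_k$, with growth exponents $D_1,\dots,D_k$, all defined on $\Omega$. Set $\mathbf N=N_1\times\cdots\times N_k$. A tuple is \emph{unlinked} if no two of its coordinates are linked. We first observe that tuples of particles return very often to any set they visit.

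\begin{lemma}\label{lem:return}
Fix a bounded set $Q\subset\prod X_i$. For every Borel set $E\subset Q$, $T\ge2$ and $\eta>0$,
\[
\PP\bigl(\exists z\in\mathbf N\cap E:\ A_T\ind E(z)\le\eta\bigr)\lesssim\eta^{1/k}(\log T)^C.
\]
\end{lemma}

\begin{proof}
Let $E'=\{z\in E:A_T\ind E(z)\le\eta\}$. After a visit to $E'$ at a time $t_0\in[0,T]$, an orbit spends at most $\eta T$ in $E$ during $[t_0,T]$. Hence $A_T\ind{E'}\le\eta$ everywhere. A tuple that visits $Q$ during $[0,T]$ has its coordinates in balls of radius $O(\log T)$ around the base points. Let $K_i$ be the number of points of $N_i$ in the $i$-th ball. By stationarity,
\[
\PP(\mathbf N\cap E'\ne\emptyset)=\EE\Bigl[\frac1T\int_0^T\ind{\{\mathbf Nu_t\cap E'\ne\emptyset\}}dt\Bigr]\le\EE\bigl[\min(1,\eta K_1\cdots K_k)\bigr].
\]
Since $\min(1,x)\le x^{1/k}$, H\"older's inequality bounds this by $\eta^{1/k}\prod_i\EE[K_i]^{1/k}$. Finally, $\EE[K_i]\lesssim(\log T)^{D_i}$.
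\end{proof}

\begin{prop}\label{prop:dichotomy}
Almost surely, every unlinked pair $z\in N_1\times N_2$ satisfies $\Delta_T(z)<T^{-\varepsilon_0}$ for all large dyadic $T$.
\end{prop}

\begin{proof}
Fix a bounded set $Q$, and let $E_T=\{z\in Q:\Delta_T(z)\ge T^{-\varepsilon_0}\}$. Choose a smooth function $F$ with $\ind{E_T}\le F\le1$, supported in the $T^{-3}$-neighbourhood of $E_T$, with $\|F\|_*\lesssim T^C$. For large $T$, we have $\Delta_T\ge T^{-2\varepsilon_0}$ on its support. A horocycle arc of unit length spends a time $O(1/T)$ in a ball of radius $1/T$, so~\eqref{eq:cover} gives $A_T^{(1)}F\lesssim T^{-1/2}$ everywhere. By~\eqref{eq:average} with $R=T$, there is a constant $C_1$ such that, for all $T_1\ge T$,
\[
\Delta_{T_1}(z)\le T^{-C_1}\ \Longrightarrow\ A_{T_1}\ind{E_T}(z)\lesssim T^{-1/2}.
\]
By Lemma~\ref{lem:return}, the probability that some pair of particles in $E_T$ has $\Delta_{T_1}\le T^{-C_1}$ is $O(T^{-1/4}(\log T_1)^C)$. This is summable over $T=2^i$ and $T_1=2^j$ with $i\le j\le i^2$. So almost surely, for all large $i$ and all pairs of particles $z\in Q$,
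\begin{equation}\label{eq:propagation}
\Delta_{2^i}(z)\ge2^{-\varepsilon_0i}\ \Longrightarrow\ \Delta_{2^j}(z)\ge2^{-C_1i}\quad\text{for }i\le j\le i^2.
\end{equation}
If the left-hand inequality holds for a large $i$, it therefore holds for every integer in $[C_1i/\varepsilon_0,i^2]$, and by iteration for all large integers. Taking $i=\lceil\sqrt j\,\rceil$ in~\eqref{eq:propagation}, we then see that $z$ is linked.
\end{proof}

\begin{theo}\label{thm:independence}
The measure
\[
\sigma(E):=\EE\bigl[\#\{z\in\mathbf N\cap E:z\text{ is unlinked}\}\bigr]
\]
is a finite multiple of the Haar measure of $X_1\times\cdots\times X_k$.
\end{theo}

\begin{proof}
We use induction on $k$, the case $k=1$ being clear.

\emph{Decorrelation.} There is $\varepsilon>0$ such that, almost surely, each unlinked $z\in\mathbf N$ satisfies
\begin{equation}\label{eq:decorrelated}
\Delta_T(z)\le T^{-\varepsilon}\quad\text{for all large dyadic }T.
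\end{equation}
For $k=2$ this is Proposition~\ref{prop:dichotomy}. For $k\ge3$, the induction hypothesis shows that $(z_1,z_2)$ and $(z_1,z_3,\dots,z_k)$ almost surely avoid any given Haar null sets. So $(z_1,z_2)$ is $T$-regular for all large dyadic $T$. By the Borel--Cantelli lemma and Fubini's theorem, $z_1$ is exceptional in Proposition~\ref{prop:tuples} for only finitely many dyadic $T$. This proves~\eqref{eq:decorrelated}. After decreasing $\varepsilon$, it also holds for the shorter tuples $(z_i,\dots,z_k)$, $i<k$.

\emph{Local finiteness.} Let $F=f_1\otimes\cdots\otimes f_k$, with $f_i\in C_c^\infty(X_i)$ nonnegative and nonzero. Write $s=\log T$ and $\bar D=\sum_iD_i$. Apply~\eqref{eq:average} to the coordinates $1,\dots,k-1$ in turn, with $R$ a small fixed power of $T$. By~\eqref{eq:decorrelated} the error terms are polynomially small in $T$, and Lemma~\ref{lem:heat}(i) bounds the main terms. Thus, almost surely, each unlinked $z\in\mathbf N$ satisfies, for all large dyadic $T$,
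\begin{equation}\label{eq:frequency}
A_TF(z)\le Ks^{-\bar D/2},\qquad K:=C\,c(f_1)\cdots c(f_k),
\end{equation}
where $C$ does not depend on $F$. Let $E_T$ be the set of $z$ which satisfy~\eqref{eq:frequency} and $|z_ia_s|\le C_\delta\sqrt s$ for all $i$, with $\delta=1/(8k)$.

Let $V$ be the sum of $F(z)$ over the unlinked $z\in\mathbf N$, so that $\EE[V]=\sigma(F)$. Fix $\ell>0$ and put $V'=V\ind{\{V\le\ell\}}$. Let $V'_T\le V'$ be the contribution to $V'$ of the tuples in $E_T$. Suppose $\EE[V']>0$. The measure
\[
\EE\Bigl[\ind{\{V\le\ell\}}\sum_{z\in\mathbf N\text{ unlinked}}F(z)\delta_z\Bigr]
\]
is finite and has absolutely continuous marginals. So~\eqref{eq:frequency} and Lemma~\ref{lem:heat}(ii) give $\EE[V'-V'_T]\le\EE[V']/4$ for large dyadic $T$. By Markov's inequality, with probability at least $1/2$,
\begin{equation}\label{eq:markov}
\frac1T\int_0^TV'\circ S_t\,dt\le\frac{\EE[V']}2+\frac1T\int_0^TV'_T\circ S_t\,dt .
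\end{equation}

As in Lemma~\ref{lem:return}, $A_T(F\ind{E_T})\le Ks^{-\bar D/2}$ everywhere. Since $u_ta_s=a_su_{t/T}$, a tuple that visits $E_T$ during $[0,T]$ has its $i$-th coordinate in the set $\{x:|xa_s|\le C_\delta\sqrt s+C\}$, whose measure is $O(s^{D_i/2})$. With probability at least $3/4$, the number of such tuples in $\mathbf N$ is therefore $O(s^{\bar D/2})$. In that case the last term of~\eqref{eq:markov} is $O(K)$. The left-hand side tends to $\EE[V']$ by the ergodic theorem. Hence $\EE[V']\lesssim K$, and letting $\ell\to\infty$ we get
\begin{equation}\label{eq:finite}
\sigma(F)\le C\,c(f_1)\cdots c(f_k),
\end{equation}
with $C$ independent of $F$. In particular $\sigma$ is locally finite.

\emph{Invariance in each coordinate.} The measure $\sigma$ is invariant under the diagonal flow. Let $F\in C_c^\infty$ be supported in a compact set $Q$, and put $F'=(\partial_u^{(1)})^7F$. By Lemma~\ref{lem:return} and the Borel--Cantelli lemma, $\sigma$-almost every $z\in Q$ satisfies $A_T\ind Q(z)\ge T^{-\varepsilon/2}$ for all large dyadic $T$. Its orbit thus spends an infinite time in $Q$. Moreover $A_TF'(z)/A_T\ind Q(z)\to0$ along dyadic $T$, by~\eqref{eq:derivative} and~\eqref{eq:decorrelated}. By Hopf's ratio ergodic theorem, the integral of this limit over $Q$ is $\sigma(F')$. So $\sigma(F')=0$.

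It follows that $t\mapsto\sigma((f_1\circ u_t)\otimes f_2\otimes\cdots\otimes f_k)$ is a polynomial. It is bounded by~\eqref{eq:finite}, because $c(f_1\circ u_t)=c(f_1)$. Hence it is constant. Thus $f_1\mapsto\sigma(f_1\otimes\cdots\otimes f_k)$ defines an invariant, absolutely continuous Radon measure on $X_1$, that is, a multiple of $m$. The same holds for every coordinate, and the theorem follows.
\end{proof}

\section{Application to the structure of $U$-point processes}\label{sec:structure}

Let $\Y$ be the standard Borel space of nonempty locally finite subsets of $X$ contained in a single commensurability class. The flow acts on $\Y$. The clusters of a $U$-point process form a point process $\Xi$ on $\Y$.

\begin{theo}\label{thm:structure}
Let $N$ be a $U$-point process on a nilpotent cover. Assume that, almost surely, any two linked points of $N$ are commensurable. Then $\Xi$ is distributed as the union of the following independent objects:
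\begin{itemize}
\item a Poisson process on $\Y$, whose intensity is $\sigma$-finite and invariant, with no invariant set of finite positive measure;
\item an at most countable family of independent random elements of $\Y$, each with an ergodic invariant law.
\end{itemize}
Either part may be empty.
\end{theo}

\begin{proof}
Let $\rho_k$ be the $k$-th factorial moment measure of $\Xi$, that is, the intensity of the $k$-tuples of distinct clusters, and let $\rho=\rho_1$. For bounded $Q\subset X$, let $\Y_Q$ be the set of elements of $\Y$ which meet $Q$. Points in distinct clusters are unlinked, so $\rho_k(\Y_Q^k)<\infty$ by Theorem~\ref{thm:independence}. We first prove that $\rho_k$ is invariant under the flow in each coordinate separately.

For $w\in G$ with $\Gamma w\in N$, define the \emph{shape} of its cluster by
\[
\kappa(w)=(\kappa_g(w))_{g\in\Comm},\qquad\kappa_g(w)=\{t\in\RR:\Gamma gwu_t\in N\}.
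\]
The cluster of $\Gamma w$ is $\{\Gamma gwu_t:g\in\Comm,\ t\in\kappa_g(w)\}$. The shape does not change when $N$ and $w$ are both moved by the flow. Let $\mathcal A$ be a measurable set of shapes depending only on the coordinates in a finite set $I\subset\Comm$ containing $e$. The group $\Gamma_I=\bigcap_{g\in I}g^{-1}\Gamma g$ is normal in the cocompact lattice $\bigcap_{g\in I}g^{-1}\Gamma_0g$. The quotient is infinite and embeds in $(\Gamma_0/\Gamma)^I$. So $\Gamma_I\backslash G$ is a nilpotent cover, on which
\[
N_{\mathcal A}:=\{\Gamma_Iw:\Gamma w\in N,\ \kappa(w)\in\mathcal A\}
\]
is a $U$-point process.

Take $k$ such sets $\mathcal A_1,\dots,\mathcal A_k$. Almost surely, a tuple in $\prod_iN_{\mathcal A_i}$ is unlinked if and only if its images in $X$ lie in distinct clusters. Indeed, by Theorem~\ref{thm:independence}, pairs of points of $N$ in distinct clusters avoid any given null set. This applies to the image in $X^2$ of the linked pairs of the covers, which is null by Proposition~\ref{prop:thin}. Conversely, by the same theorem, unlinked pairs in the covers avoid the null set of pairs with commensurable images.

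Let $\mu_k$ be the intensity of the tuples $(w_i,\kappa(w_i))_{i\le k}$, where the $\Gamma w_i$ are points of $N$ in distinct clusters. By Theorem~\ref{thm:independence}, $\mu_k(\,\cdot\times\mathcal A_1\times\cdots\times\mathcal A_k)$ is a finite multiple of the Haar measure of $G^k$. Therefore
\begin{equation}\label{eq:shape}
\mu_k=\mathrm{Haar}^{\otimes k}\otimes\nu_k
\end{equation}
for a finite measure $\nu_k$ on $k$-tuples of shapes. In particular $\mu_k$ is invariant when a single $w_i$, and with it the cluster $\xi_i$ determined by $w_i$ and its shape, is moved by $u_t$.

Choose nonnegative Borel weights $\omega_i(w,\xi)$ with $\sum_{w:\Gamma w\in\xi}\omega_i(w,\xi)=1$ for all $\xi\in\Y$. For any such choice, and any $\Psi\ge0$,
\[
\int\Psi\,d\rho_k=\int\Psi(\xi_1,\dots,\xi_k)\prod_i\omega_i(w_i,\xi_i)\,d\mu_k .
\]
The weight $\omega_i(wu_t,\xi u_t)$ is also admissible, so $\rho_k$ has the announced invariance.

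We now identify $\rho_k$. If $B\subset\Y$ is invariant and $\rho(B)<\infty$, then $\Xi(B)$ is almost surely constant, so $\rho(B)$ is an integer. Hence $\Y$ splits into at most countably many invariant sets $B_j$, $j\ge1$, on which $\rho$ is ergodic with integer mass $n_j\ge1$, and an invariant set $B_0$ with no invariant subset of finite positive measure. Put $n_0=\infty$.

Let $E_1,\dots,E_k$ be measurable sets, each contained in some $\Y_Q$ and in some $B_j$. Put $E=E_2\times\cdots\times E_k$, and let $\Xi^{(k-1)}(E)$ be the number of tuples of distinct clusters in $E$. By the invariance just proved,
\[
\EE\bigl[\Xi(E_1)\circ S_t\cdot\Xi^{(k-1)}(E)\bigr]=\rho_k(E_1\times E)+\sum_{i=2}^k\int_E\ind{E_1}(\xi_iu_t)\,d\rho_{k-1}.
\]
We average over $t\in[0,T]$ and let $T\to\infty$. On the left we use the mean ergodic theorem, since $\Xi(\Y_Q)$ has all its moments. On the right we use Birkhoff's theorem on $(\Y,\rho)$ and dominated convergence. If $E_1\subset B_j$, and if exactly $n$ of the sets $E_2,\dots,E_k$ lie in $B_j$, we get
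\[
\rho_k(E_1\times E)=\Bigl(1-\frac n{n_j}\Bigr)\rho(E_1)\,\rho_{k-1}(E).
\]
This recursion gives the factorial moment measures of the following process: a Poisson process of intensity $\rho|_{B_0}$ together with, for each $j\ge1$, $n_j$ points of law $\rho|_{B_j}/n_j$, all independent. As $\rho_k\le\rho^{\otimes k}$, these moments determine the law of $\Xi$.
\end{proof}

\begin{remark}
Conversely, any superposition of this form is invariant. Formula~\eqref{eq:shape} with $k=1$ completes the description: seen from a typical particle, the shape of the cluster is independent of the position of the particle.
\end{remark}

\begin{corollary}\label{cor:FS}
For a $U$-point process $N$ on a nilpotent cover, the following are equivalent:
\begin{enumerate}
\item $N$ is a Poisson process;
\item its pair correlation measure is absolutely continuous with respect to $m\otimes m$;
\item almost surely, no two distinct points of $N$ are linked.
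\end{enumerate}
\end{corollary}

\begin{proof}
Clearly (1) implies (2), and (2) implies (3) by Proposition~\ref{prop:thin}. Assume (3). Then (2) holds by Theorem~\ref{thm:independence}, so all clusters are single points. Theorem~\ref{thm:structure} applies. Its second part is empty, because $m$ has no invariant set of finite positive measure.
\end{proof}

\section{The arithmetic case}\label{sec:arithmetic}

We now assume that $\Gamma_0$ is arithmetic, and refer to~\cite{MR} for the following facts. There are a totally real number field $\mathbb K$ and a quaternion algebra $\mathcal B\subset M_2(\RR)$ over $\mathbb K$, ramified at all other real places, such that $\Gamma_0$ is commensurable with the image in $G$ of the group $\mathcal O^1$ of norm one elements of an order $\mathcal O$. The group $\Comm$ is the image of the elements of $\mathcal B$ with positive determinant.

Fix a $\mathbb K$-basis of $\mathcal B$ in which $\mathcal O$ has integral coordinates. An element of $\mathcal B$ has \emph{height} at most $H$ if its coordinates are algebraic integers whose conjugates are all bounded by $H$. An element $\beta\in\mathcal O^1$ has height $O(\|\beta\|)$, since its other conjugates lie in a compact group. We will use Liouville's inequality: a nonzero algebraic integer of $\mathbb K$ whose conjugates are bounded by $H$ has absolute value at least $H^{-[\mathbb K:\mathbb Q]}$.

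\begin{theo}\label{thm:arithmetic}
If $\Gamma_0$ is arithmetic, any two linked points of $X$ are commensurable. Consequently, every $U$-point process on $X$ has the form described in Theorem~\ref{thm:structure}.
\end{theo}

\begin{proof}
Let $\Gamma x$ and $\Gamma y$ be linked. Let $T$ be large and dyadic, and put $s=\log T$, $q=\lfloor T^\alpha\rfloor$, $T'=T/q$ and $\eta=T^{-\varepsilon}$. Here $\alpha>0$ is small, and $\varepsilon$ is small in terms of $\alpha$. The exponents $C$ below do not depend on $\alpha$ or $\varepsilon$. Write $xa_s=\gamma\xi$ and $ya_s=\tilde\gamma\tilde\xi$, with $\gamma,\tilde\gamma\in\Gamma_0$ and $\xi,\tilde\xi$ in a fixed compact set. Put $\zeta=\xi\tilde\xi^{-1}$.

\emph{Common loops.} Set $w=\Gamma xa_s$ and $\tilde w=\Gamma ya_s$. There are $\psi=\psi_{j_1}$ and $\chi=\chi_{j_2}$ with $|\langle\psi^T_w,\chi^T_{\tilde w}\rangle|\ge\eta$. For at least $\eta q/2$ indices $i<q$ we have $|\langle\psi^{T'}_{w^{(i)}},\chi^{T'}_{\tilde w^{(i)}}\rangle|\ge\eta/2$, and the corresponding points $\tilde w^{(i)}$ lie in a ball of radius $O(\log T)$. Let $c$ be a small constant. By the pigeonhole principle, there is a point $\tilde w_*$ such that, for $\gtrsim\eta^4q(\log T)^{-D}$ of these indices, $\tilde w^{(i)}g_i=\tilde w_*$ with $d(g_i,e)\le c\eta$. By the first estimate in~\eqref{eq:lip}, applied on $X^2$,
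\[
w^{(i)}g_i\in Z_{T'}(\chi^{T'}_{\tilde w_*},\eta/4).
\]
Theorem~\ref{thm:sieve} with $\theta=\alpha/4$ now yields a set $I$ of at least $q^{1/2}$ such indices for which the points $w^{(i)}g_i$ lie in one ball of radius $1/T'$.

Put $k_i=u_{i/q}a_{-\log q}g_i=a_{-\log q}u_ig_i$. These elements are distinct and have norm $O(q^{1/2})$. Fix $j\in I$. Since $\Gamma$ is normal in $\Gamma_0$, for each $i\in I$ there is $e_i\in G$ with $d(e_i,e)\le2/T'$ such that
\[
\tilde\beta_i:=\tilde\xi k_ik_j^{-1}\tilde\xi^{-1}\in\Gamma,\qquad\beta_i:=\xi k_ie_ik_j^{-1}\xi^{-1}\in\Gamma .
\]
With suitable lifts to $\mathrm{SL}_2(\RR)$, these have norm $O(q)$ and satisfy $\|\beta_i\zeta-\zeta\tilde\beta_i\|\lesssim q^2/T$.

An abelian subgroup of $\Gamma_0$ is cyclic. As translation lengths are bounded below, it has $O(\log q)$ elements of norm $O(q)$. So two of the $\tilde\beta_i$ do not commute, and neither do their nonzero powers. Raising them and the corresponding $\beta_i$ to a fixed power, we obtain $\beta,\beta',\tilde\beta,\tilde\beta'\in\mathcal O^1$, of height at most $q^C$, such that $\tilde\beta$ and $\tilde\beta'$ do not commute and the linear map
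\[
\Lambda:M_2(\RR)\to M_2(\RR)^2,\qquad\Lambda(M)=(\beta M-M\tilde\beta,\ \beta'M-M\tilde\beta')
\]
satisfies $\|\Lambda(\zeta)\|\le q^C/T$.

\emph{An element of the commensurator.} In the chosen basis, the entries of $\Lambda$ are algebraic integers with conjugates bounded by $q^C$. By Liouville's inequality its nonzero minors, and hence its nonzero singular values, are at least $q^{-C}$ in absolute value. So $\zeta$ lies within $q^C/T$ of $\ker\Lambda$. For $\alpha$ small, this kernel therefore contains a matrix of positive determinant. It is one-dimensional, because only scalars commute with both $\tilde\beta$ and $\tilde\beta'$. By Cramer's rule it is spanned by an element of $\mathcal B$ of height at most $q^C$. The image $b_T\in\Comm$ of this element satisfies $d(b_T,\zeta)\le q^C/T$. Thus $c_T:=\gamma b_T\tilde\gamma^{-1}\in\Comm$ satisfies
\begin{equation}\label{eq:close}
d(xa_s,c_Tya_s)\le q^C/T\quad\text{in }G.
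\end{equation}

\emph{Independence of the scale.} When $T$ is replaced by $2T$, the elements $\gamma$ and $\tilde\gamma$ are multiplied on the right by elements of a fixed finite subset of $\Gamma_0$. Hence $\gamma^{-1}c_{2T}\tilde\gamma$ is also within $q^C/T$ of $\zeta$, and is represented by an element of height at most $q^C$. Consider the $2\times2$ minors formed from the coordinates of this representative and of the representative of $b_T$. They are algebraic integers of absolute value at most $q^C/T$, with conjugates bounded by $q^C$. For $\alpha$ small they vanish, by Liouville's inequality. This means that $c_{2T}=c_T$.

So $c_T$ is eventually equal to some $c_\infty\in\Comm$. By~\eqref{eq:close}, $a_{-s}(x^{-1}c_\infty y)a_s\to e$ along a sequence $s\to\infty$. This forces $x^{-1}c_\infty y\in U$.
\end{proof}

\begin{remark}
Arithmeticity was used only in this section. We do not know whether linked points are commensurable for every $\Gamma_0$. Our arguments also rely on the geometry of the horocycle flow, so they do not settle the moment question of~\cite{splittings} for an abstract transformation with property~(P).
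\end{remark}

\begin{thebibliography}{99}

\bibitem{Bass} H.~Bass, \emph{The degree of polynomial growth of finitely generated nilpotent groups}, Proc. London Math. Soc. \textbf{25} (1972), 603--614.

\bibitem{Burger} M.~Burger, \emph{Horocycle flow on geometrically finite surfaces}, Duke Math. J. \textbf{61} (1990), 779--803.

\bibitem{CHH} M.~Cowling, U.~Haagerup, and R.~Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. \textbf{387} (1988), 97--110.

\bibitem{EMV} M.~Einsiedler, G.~Margulis, and A.~Venkatesh, \emph{Effective equidistribution for closed orbits of semisimple groups on homogeneous spaces}, Invent. Math. \textbf{177} (2009), 137--212.

\bibitem{FS} C.~Foia\c{s} and \c{S}.~Str\u{a}til\u{a}, \emph{Ensembles de Kronecker dans la th\'eorie ergodique}, C. R. Acad. Sci. Paris S\'er. A-B \textbf{267} (1968), A166--A168.

\bibitem{sushis} \'E.~Janvresse, E.~Roy, and T.~de~la Rue, \emph{Poisson suspensions and SuShis}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{50} (2017), 1301--1334.

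\bibitem{nfc} \'E.~Janvresse, E.~Roy, and T.~de~la Rue, \emph{Nearly finite Chacon transformation}, Ann. H. Lebesgue \textbf{2} (2019), 369--414.

\bibitem{splittings} \'E.~Janvresse, E.~Roy, and T.~de~la Rue, \emph{Ergodic Poisson splittings}, Ann. Probab. \textbf{48} (2020), 1266--1285; arXiv:1811.08174.

\bibitem{Kaimanovich} V.~A. Kaimanovich, \emph{Ergodic properties of the horocycle flow and classification of Fuchsian groups}, J. Dynam. Control Systems \textbf{6} (2000), 21--56.

\bibitem{LS} F.~Ledrappier and O.~Sarig, \emph{Invariant measures for the horocycle flow on periodic hyperbolic surfaces}, Israel J. Math. \textbf{160} (2007), 281--315.

\bibitem{LMW} E.~Lindenstrauss, A.~Mohammadi, and Z.~Wang, \emph{Effective equidistribution for some one parameter unipotent flows}, arXiv:2211.11099.

\bibitem{MR} C.~Maclachlan and A.~W. Reid, \emph{The arithmetic of hyperbolic 3-manifolds}, Graduate Texts in Mathematics, vol.~219, Springer, 2003.

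\bibitem{Marcus} B.~Marcus, \emph{The horocycle flow is mixing of all degrees}, Invent. Math. \textbf{46} (1978), 201--209.

\bibitem{MO} A.~Mohammadi and H.~Oh, \emph{Classification of joinings for Kleinian groups}, Duke Math. J. \textbf{165} (2016), 2155--2223.

\bibitem{Pan} W.~Pan, \emph{Joining measures for horocycle flows on abelian covers}, J. Mod. Dyn. \textbf{12} (2018), 17--54.

\bibitem{Ratner83} M.~Ratner, \emph{Horocycle flows, joinings and rigidity of products}, Ann. of Math. \textbf{118} (1983), 277--313.

\bibitem{Ratner87} M.~Ratner, \emph{The rate of mixing for geodesic and horocycle flows}, Ergodic Theory Dynam. Systems \textbf{7} (1987), 267--288.

\bibitem{SC} L.~Saloff-Coste, \emph{A note on Poincar\'e, Sobolev, and Harnack inequalities}, Internat. Math. Res. Notices (1992), no.~2, 27--38.

\bibitem{Sarig} O.~Sarig, \emph{Invariant Radon measures for horocycle flows on Abelian covers}, Invent. Math. \textbf{157} (2004), 519--551.

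\bibitem{Venkatesh} A.~Venkatesh, \emph{Sparse equidistribution problems, period bounds and subconvexity}, Ann. of Math. \textbf{172} (2010), 989--1094.

\end{thebibliography}

\end{document}
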